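\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\mathrm{ad}}

\begin{document}

\title{On quotients of Banach--Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the quotient of a Banach--Lie group by a Lie subgroup, whose Lie algebra need not be complemented, is a manifold exactly when the cosets admit a transverse connection near the identity. The charts are built from the spray of this connection. The condition fails already for a Heisenberg group, so the quotient problem has a negative answer. We also construct a Banach Lie--Poisson space containing a point through which no symplectic leaf passes.
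\end{abstract}

\tableofcontents

\section{Introduction}

The familiar rule that \emph{``the cosets of a Lie subgroup form a manifold''} comes, for Banach--Lie groups, with a proviso (see \cite{Bo,Ne} for background). The usual charts of $G/H$ are slices transverse to $H$, and a slice exists only if the Lie algebra $\h$ has a closed complement in $\g$. However, $\g/\h$ is a Banach space in any case, and the \textbf{quotient problem} asks whether $G/H$ is always a manifold modelled on it (see Subsection \ref{sub:criterion} for the definitions). The answer is the following:

\begin{theorem}\label{thm:main}
Let $H$ be a Lie subgroup of a Banach--Lie group $G$. Then $G/H$ is a manifold if and only if the cosets of $H$ admit a transverse connection near the identity. This condition can fail. There is a two-step nilpotent group $G$, modelled on a separable reflexive space, with an abelian Lie subgroup $H$, such that $G/H$ has no Banach manifold structure for which $G$ acts smoothly.
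\end{theorem}

The theorem has a constructive half and an obstructive half:
\begin{itemize}
\item[(A)] A transverse connection determines a chart of $G/H$, even when there is no slice.
\item[(B)] The existence of such a connection requires the isotropy representation $\h\to\LL(\g/\h)$ to extend to a bounded linear map on $\g$, and this is a genuine restriction.
\end{itemize}

The case of a complemented subalgebra is classical \cite[Chapter III]{Bo}. Gl\"ockner and Neeb \cite{GN} removed the complement when $H$ is normal, and An and Neeb \cite{AN} proved an implicit function theorem without complements. For the general quotient problem we refer to the survey \cite{Ne}. To our knowledge, neither a counterexample nor a criterion was available.

\medskip

Part (A) follows from a Frobenius theorem without complements (Theorem \ref{thm:frob}). Put $X=\g/\h$, and let $\theta$ be the left Maurer--Cartan form of $G$ followed by the projection to $X$. A \textbf{transverse connection} is an $\LL(X)$-valued one-form $\Gamma$ whose torsion $d\theta+\Gamma\wedge\theta$ and curvature $d\Gamma+\Gamma\wedge\Gamma$ vanish whenever one argument lies in $\ker\theta$. It produces a chart as follows:
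\begin{itemize}
\item the spray of $\Gamma$ is the equation $\frac{d}{dt}\theta(\dot\gamma)+\Gamma(\dot\gamma)\theta(\dot\gamma)=0$ for paths $\gamma$ in $G$;
\item every $g$ near the identity $e$ is the end point of short solutions starting at $e$;
\item all of these have the same transverse velocity $\Phi(g)=\theta(\dot\gamma(0))$;
\item $\Phi(g)$ is smooth in $g$, depends only on $gH$, and is a chart of $G/H$.
\end{itemize}
This recovers the theorem of Gl\"ockner and Neeb. It also shows that $G/H$ is a manifold whenever $\g/\h$ has an invariant Hilbert norm (Corollary \ref{cor:cases}), and that so is the orbit of a normal operator under the unitary group of any Banach ideal (Example \ref{ex:ideals}). For arithmetic mean closed ideals, the last statement is due to Belti\c{t}\u{a} and Larotonda \cite{BL}.

Complements are also assumed in the known constructions of symplectic leaves of Banach Poisson manifolds \cite{OR,BR}, and in the Stefan--Sussmann theorem for Banach--Lie algebroids \cite{Pe}. They cannot simply be dropped there either:

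\begin{theorem}\label{thm:leaves}
There are a separable reflexive nilpotent Banach--Lie algebra $\kk$ and a point $\mu\in\kk^*$ such that the characteristic distribution of the Lie--Poisson structure of $\kk^*$ has no integral manifold through $\mu$.
\end{theorem}

\noindent{\bf Sprays vs slices.} The method is taken from Cabrera, M\u{a}rcu\c{t} and Salazar \cite{CMS}. Crainic and Fernandes \cite{CF} had obtained local integrations of Lie algebroids from a transversal in a space of paths. In \cite{CMS} the local groupoid is instead written down from a spray, and its properties are deduced from a formula for variations of paths. (For local integration of Banach--Lie algebroids, see \cite{Sh}.) We apply this idea in a situation where transversals do not exist. The new difficulty is that the spray prescribes velocities only modulo $\ker\theta$, so it has no flow, and smoothness has to come from a descent argument. In finite dimensions, transverse connections are the projectable connections of foliation theory \cite{Mo}, and the invariant ones go back to Nomizu \cite{No}. The examples for Theorem \ref{thm:leaves} use the twisted sums of Kalton and Peck \cite{KP}.

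\medskip

\noindent{\bf Contents.} Section \ref{sec:frob} proves the Frobenius theorem. Section \ref{sec:quot} deduces the criterion of Theorem \ref{thm:main} and its applications. Section \ref{sec:counter} contains the counterexamples and the proof of Theorem \ref{thm:leaves}. The descent lemma is proved in the appendix.

\section{The first integral associated to a spray}\label{sec:frob}

In this section we characterize the distributions on a Banach manifold that are locally tangent to the fibers of a smooth map.

\subsection{Weak submersions: notations and conventions}

All spaces and manifolds are real Banach spaces and manifolds. We write $\LL(E,X)$ for the bounded operators, and $\LL(X)=\LL(X,X)$. Recall that if $\theta_0\in\LL(E,X)$ is onto, then there is a constant $C$ such that, for every $\theta$ near $\theta_0$, each $x\in X$ has a preimage under $\theta$ of norm at most $C|x|$. The letter $C$ denotes constants which may change from line to line.

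A \textbf{weak submersion} is a smooth map whose differential is onto at every point. The kernels need not be complemented. Weak submersions are open maps, and they have the following properties, proved in Appendix \ref{app}.

\begin{lemma}\label{lem:descent}
\begin{enumerate}
\item[(1)] Let $\theta_x\in\LL(E,X)$ and $\beta_x\in\LL(E,Y)$ be smooth families, with $\theta_x$ onto and $\ker\theta_x\subset\ker\beta_x$. Then $\beta_x=A_x\theta_x$ for a unique family $A_x\in\LL(X,Y)$, and this family is smooth.
\item[(2)] Let $\Xi:P\to N$ be a weak submersion, and let $f$ be a map from $\Xi(P)$ to a manifold. If $f\circ\Xi$ is smooth, then so is $f$.
\item[(3)] Let $\Xi:P\to N$ be a weak submersion, and let $m:P\to Y$ be smooth, with $\ker d\Xi\subset\ker dm$ at all points. Then every point of $P$ has an open neighborhood $U$ on which $m=f\circ\Xi$, with $f$ smooth on $\Xi(U)$.
\end{enumerate}
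\end{lemma}

\subsection{Transverse connections}

Let $P$ be a manifold, and let $\theta$ be a smooth one-form on $P$, with values in a Banach space $X$, which is onto at every point. A \textbf{first integral} of $\theta$ is a weak submersion $\Phi$, from an open subset of $P$ to $X$, with $\ker d\Phi=\ker\theta$.

\begin{definition}
A \textbf{transverse connection} for $\theta$ is a smooth $\LL(X)$-valued one-form $\Gamma$ whose torsion and curvature,
\begin{align*}
T(u,w)&=d\theta(u,w)+\Gamma(u)\theta(w)-\Gamma(w)\theta(u),\\
R(u,w)&=d\Gamma(u,w)+[\Gamma(u),\Gamma(w)],
\end{align*}
vanish whenever $\theta(w)=0$.
\end{definition}

\begin{theorem}\label{thm:frob}
The form $\theta$ has a first integral near a point $x_0$ if and only if it has a transverse connection near $x_0$.
\end{theorem}

The proof rests on a formula for variations of paths, which plays the role that \cite[Proposition 1.3]{CF} plays in \cite{CMS}. Fix a transverse connection $\Gamma$ and a chart, so that $P$ is open in a Banach space $E$ and $x_0=0$. Let
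\[\PP=\{\gamma\in C^1([0,1],E):\gamma(0)=0\},\qquad \|\gamma\|=\sup_t|\dot\gamma(t)|.\]
For small $\gamma\in\PP$, define $\tau(t)\in GL(X)$ and $v_\gamma(t)\in X$ by
\[\dot\tau=\tau\,\Gamma(\dot\gamma),\quad\tau(0)=1,\qquad v_\gamma=\tau\,\theta(\dot\gamma).\]
The path $\gamma$ solves the \textbf{spray equation} $\frac{d}{dt}\theta(\dot\gamma)+\Gamma(\dot\gamma)\theta(\dot\gamma)=0$ exactly when $v_\gamma$ is constant. The map $\gamma\mapsto v_\gamma\in C([0,1],X)$ is smooth. Indeed, composition with a smooth map is a smooth operation on continuous paths, and the solution of a linear ODE depends analytically on its coefficient.

\begin{lemma}\label{lem:var}
Let $v'$ be the derivative of $\gamma\mapsto v_\gamma$ in the direction $w\in\PP$, and put $J(t)=\tau(t)\,\theta_{\gamma(t)}(w(t))$. Then
\begin{equation}\label{eq:var}
v'=\dot J-\tau\,T(\dot\gamma,w)-\Big(\int_0^t\tau\,R(\dot\gamma,w)\,\tau^{-1}\,ds\Big)v_\gamma .
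\end{equation}
Moreover, there is a neighborhood of $0$ in $\PP$ with the following property. If $\gamma$ belongs to it, and $w$ is such that $v'$ is a constant $c\in X$, then
\begin{equation}\label{eq:est}
|J(1)-c|\le\tfrac13|c|.
\end{equation}
\end{lemma}

\begin{proof}
Primes denote derivatives along $\epsilon\mapsto\gamma+\epsilon w$. Put $a=\theta(\dot\gamma)$, $b=\theta(w)$, $\alpha=\Gamma(\dot\gamma)$ and $\beta=\Gamma(w)$. Then
\[T(\dot\gamma,w)=\dot b-a'+\alpha b-\beta a,\qquad R(\dot\gamma,w)=\dot\beta-\alpha'+[\alpha,\beta].\]
From $\dot\tau=\tau\alpha$ we obtain
\[\frac{d}{dt}(\tau'\tau^{-1})=\tau\alpha'\tau^{-1},\qquad \frac{d}{dt}(\tau\beta\tau^{-1})=\tau(\dot\beta+[\alpha,\beta])\tau^{-1}.\]
Hence $k=\tau'\tau^{-1}-\tau\beta\tau^{-1}$ satisfies $k(0)=0$ and $\dot k=-\tau R(\dot\gamma,w)\tau^{-1}$. Therefore
\[v'=\tau'a+\tau a'=kv_\gamma+\tau\beta a+\tau\big(\dot b+\alpha b-\beta a-T(\dot\gamma,w)\big),\]
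which is \eqref{eq:var}, because $\dot J=\tau(\dot b+\alpha b)$.

Near $0\in E$, every vector $w$ is congruent modulo $\ker\theta$ to one of norm at most $C|\theta(w)|$. Since $\Gamma$ is transverse, this gives
\[|T(u,w)|+\|R(u,w)\|\le C|u|\,|\theta(w)|.\]
So, for $\gamma$ small enough, \eqref{eq:var} implies $\|v'-\dot J\|_\infty\le\frac14\|J\|_\infty$ for all $w$. Suppose that $v'=c$. As $J(0)=0$, we get $\|J\|_\infty\le|c|+\frac14\|J\|_\infty$. Thus $|J(1)-c|\le\frac14\|J\|_\infty\le\frac13|c|$.
\end{proof}

\subsection{The construction of the first integral}

\begin{proof}[Proof of Theorem \ref{thm:frob}]
Let $\Phi$ be a first integral. By Lemma \ref{lem:descent}(1), $d\Phi=A\theta$ with $A$ smooth, and each $A_x$ is bijective. Then $\Gamma=A^{-1}dA$ has $R=0$, and $d(A\theta)=0$ gives $T=0$. We prove the converse in three steps.

\smallskip
\noindent\emph{Step 1. A weak submersion on the space of paths.} Let $C_0$ be the space of continuous maps $[0,1]\to X$ with integral zero. For small $\gamma\in\PP$, put
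\[m(\gamma)=\int_0^1v_\gamma\,dt\in X,\qquad \Xi(\gamma)=\big(\gamma(1),\,v_\gamma-m(\gamma)\big)\in E\times C_0.\]
Thus $\Xi^{-1}(x,0)$ consists of solutions of the spray equation that end at $x$. At the constant path,
\[d\Xi_0(w)=\big(w(1),\,\theta_0\dot w-\theta_0w(1)\big).\]
Let $(\xi,u)\in E\times C_0$. By the Bartle--Graves theorem \cite{BG}, $\theta_0$ has a continuous (nonlinear) right inverse, so $u=\theta_0\tilde u$ for a continuous $\tilde u$. The path $w$ with $\dot w=\xi+\tilde u-\int_0^1\tilde u$ satisfies $d\Xi_0(w)=(\xi,u)$. Hence $\Xi$ is a weak submersion on a neighborhood of $0$. We shrink this neighborhood so that \eqref{eq:est} holds on it.

\smallskip
\noindent\emph{Step 2. The velocity descends.} Suppose that $d\Xi_\gamma(w)=(\xi,0)$. Then $v'$ is the constant $c=dm_\gamma(w)$, and $J(1)=\tau(1)\theta_{\gamma(1)}(\xi)$. By \eqref{eq:est},
\begin{equation}\label{eq:iff}
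dm_\gamma(w)=0\iff\theta_{\gamma(1)}(\xi)=0.
\end{equation}
Taking $\xi=0$ shows that $\ker d\Xi\subset\ker dm$. By Lemma \ref{lem:descent}(3), $m=f\circ\Xi$ on an open neighborhood $U$ of $0$, with $f$ smooth on the open set $\Xi(U)$. For $x$ near $0$, define
\[\Phi(x)=f(x,0).\]

\smallskip
\noindent\emph{Step 3. $\Phi$ is a first integral.} Given $x$ near $0$ and $\xi\in E$, choose $\gamma\in U$ with $\Xi(\gamma)=(x,0)$, and $w$ with $d\Xi_\gamma(w)=(\xi,0)$. Then $d\Phi_x(\xi)=dm_\gamma(w)$, so \eqref{eq:iff} gives $\ker d\Phi_x=\ker\theta_x$. For $x=0$ we may take $\gamma=0$, which gives $d\Phi_0=\theta_0$. Hence $d\Phi$ is onto near $0$.
\end{proof}

\section{The manifold structure of a quotient}\label{sec:quot}

In this section we apply Theorem \ref{thm:frob} to the cosets of a Lie subgroup, and we give conditions on $(\g,\h)$ under which a transverse connection exists.

\subsection{The criterion}\label{sub:criterion}

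Let $G$ be a Banach--Lie group. A \textbf{Lie subgroup} is a closed subgroup $H$ for which there are a closed subalgebra $\h\subset\g$ and an open ball $O\subset\g$ around $0$, on which $\exp$ is an open embedding, with $\exp(O)\cap H=\exp(O\cap\h)$. Put $X=\g/\h$, let $p:\g\to X$ be the projection, and let
\[\theta=p(g^{-1}dg).\]
For $\xi\in\h$, denote by $\rho(\xi)\in\LL(X)$ the \textbf{isotropy representation}, $\rho(\xi)pa=p[\xi,a]$. We say that \textbf{$G/H$ is a manifold} if it has a manifold structure for which $q:G\to G/H$ is a weak submersion with $\ker dq=\ker\theta$.

\begin{theorem}\label{thm:criterion}
The following are equivalent:
\begin{enumerate}
\item[(a)] $G/H$ is a manifold;
\item[(b)] $\theta$ has a first integral near $e$;
\item[(c)] $\theta$ has a transverse connection near $e$.
\end{enumerate}
If they hold, then the manifold structure is unique, $G$ acts smoothly on $G/H$, and $\rho$ extends to a bounded linear map $\g\to\LL(X)$.
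\end{theorem}

\begin{proof}
By Theorem \ref{thm:frob}, (b) and (c) are equivalent. If (a) holds, then $dq_e$ identifies the model space with $X$, and $q$ followed by a chart is a first integral.

Assume (b), and write $d\Phi=A\theta$. After composing $\Phi$ with $A_e^{-1}$ and shrinking its domain, we have $\|A-1\|\le\frac12$. Let $U$ be a small open neighborhood of $e$. Any $g,g'\in U$ satisfy $g'=g\exp(a)$ with $a\in O$ small, and
\[\Phi(g')-\Phi(g)=\Big(\int_0^1A_{g\exp(ta)}\,dt\Big)pa .\]
The integral is invertible. So $\Phi(g)=\Phi(g')$ if and only if $a\in\h$, that is, if and only if $gH=g'H$. Since $q$ and $\Phi$ are open and continuous, $\Phi$ induces a homeomorphism $\varphi:q(U)\to\Phi(U)$, for the quotient topology. This topology is Hausdorff because $H$ is closed.

Consider the charts $\varphi_g(xH)=\varphi(g^{-1}xH)$, $g\in G$. Locally, $\varphi_g\circ q$ has the form $x\mapsto\Phi(g^{-1}xk)$ with $k\in H$ fixed. It is therefore a weak submersion, and the kernel of its differential is $\ker\theta$. By Lemma \ref{lem:descent}(2), the transition maps are smooth. This proves (a).

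Uniqueness follows by applying Lemma \ref{lem:descent}(2) to $q$, and smoothness of the action by applying it to $\mathrm{id}_G\times q$. Finally, let $\Gamma$ be as in (c). For $a,b\in\g$ we have $d\theta_e(a,b)=-p[a,b]$. For $\xi\in\h$, the equation $T_e(\xi,b)=0$ thus reads $\Gamma_e(\xi)pb=p[\xi,b]$. So $\Gamma_e$ extends $\rho$.
\end{proof}

\subsection{Invariant connections}

\begin{corollary}\label{cor:nomizu}
Suppose that $\rho$ has a bounded linear extension $\Lambda:\g\to\LL(X)$ such that
\begin{equation}\label{eq:equiv}
\Lambda([\xi,a])=[\rho(\xi),\Lambda(a)],\qquad\xi\in\h,\ a\in\g.
\end{equation}
Then $G/H$ is a manifold.
\end{corollary}

\begin{proof}
On left-invariant vector fields, the form $\Gamma=\Lambda(g^{-1}dg)$ has
\[T(a,b)=\Lambda(a)pb-\Lambda(b)pa-p[a,b],\qquad R(a,b)=[\Lambda(a),\Lambda(b)]-\Lambda([a,b]).\]
Both vanish when $a$ or $b$ lies in $\h$.
\end{proof}

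\begin{corollary}\label{cor:cases}
$G/H$ is a manifold in each of the following cases:
\begin{enumerate}
\item[(1)] $\h$ is an ideal (cf.\ \cite{GN});
\item[(2)] $X$ has a bounded symmetric bilinear form which identifies $X$ with $X^*$, and for which every $\rho(\xi)$ is skew;
\item[(3)] $H$ is amenable as a discrete group, $\Ad(H)$ is bounded in $\LL(\g)$, $X$ is reflexive, and $\rho$ has some bounded linear extension to $\g$.
\end{enumerate}
\end{corollary}

\begin{proof}
In case (1), take $\Lambda(a)pb=p[a,b]$.

In case (2), consider the Koszul expression
\[\kappa(a,b,c)=\langle p[a,b],pc\rangle-\langle p[b,c],pa\rangle+\langle p[c,a],pb\rangle.\]
By skewness, it vanishes when $b$ or $c$ lies in $\h$, and it equals $2\langle\rho(a)pb,pc\rangle$ when $a\in\h$. So $2\langle\Lambda(a)pb,pc\rangle=\kappa(a,b,c)$ defines a bounded extension of $\rho$. Each term of $\kappa$ is invariant under $\ad_\xi$ for $\xi\in\h$, which gives \eqref{eq:equiv}.

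In case (3), let $\Lambda$ be an extension. The maps $a\mapsto\Ad_k\Lambda(\Ad_k^{-1}a)\Ad_k^{-1}$, $k\in H$, are uniformly bounded extensions of $\rho$. Average their matrix coefficients with a left-invariant mean. Since $X$ is reflexive, the result is an $H$-equivariant extension, and differentiation gives \eqref{eq:equiv}.
\end{proof}

\begin{example}\label{ex:ideals}
Let $\mathcal H$ be a complex Hilbert space. Let $\mathcal J\subset B(\mathcal H)$ be an ideal with a complete norm such that $\|x\|\le\|x\|_{\mathcal J}$ and $\|axb\|_{\mathcal J}\le\|a\|\,\|x\|_{\mathcal J}\|b\|$. The unitaries in $1+\mathcal J$ form a Banach--Lie group $G$, whose Lie algebra $\g$ is the skew-adjoint part of $\mathcal J$. Let $\mathcal N$ be a von Neumann algebra admitting a conditional expectation $\mathbb E:B(\mathcal H)\to\mathcal N$. The logarithmic series shows that $H=G\cap\mathcal N$ is a Lie subgroup, with $\h=\g\cap\mathcal N$.

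The map $\mathbb E$ need not preserve $\mathcal J$, so it need not give a complement to $\h$. Nevertheless, for $a\in\g$, the commutator with $\mathbb E(a)$ is an operator on $\g$ of norm at most $2\|a\|_{\mathcal J}$, and it preserves $\h$. Thus
\[\Lambda(a)pb=p[\mathbb E(a),b]\]
is a bounded extension of $\rho$. It satisfies \eqref{eq:equiv} because $\mathbb E$ is an $\mathcal N$-bimodule map. Hence $G/H$ is a manifold.

The commutant of a normal operator admits such an expectation, obtained by averaging over the unitaries of the abelian von Neumann algebra which the operator generates. So the $G$-orbit of every normal operator is a manifold.
\end{example}

\section{Quotients and orbits which are not manifolds}\label{sec:counter}

In this section we complete the proof of Theorem \ref{thm:main} and prove Theorem \ref{thm:leaves}. We then show that, in general, an extension of $\rho$ does not suffice.

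\subsection{Heisenberg groups}

Let $\omega$ be a bounded skew form on $E$ which identifies $E$ with $E^*$, and let $L\subset E$ be a subspace equal to its own $\omega$-orthogonal. Consider
\[G=E\times\R,\qquad(a,s)(b,t)=\big(a+b,\,s+t+\tfrac12\omega(a,b)\big),\qquad H=L\times\{0\}.\]
The exponential map is the identity, and $H$ is an abelian Lie subgroup. The bracket is $[a,b]=\omega(a,b)z$ for $a,b\in E$, where $z=(0,1)$ spans the center.

\begin{proposition}\label{prop:heis}
Suppose that $L$ has no closed complement in $E$. Then, in any $C^2$ action of $G$ on a manifold, a point fixed by $H$ is also fixed by the center. In particular, $G/H$ has no manifold structure for which the action of $G$ is $C^2$.
\end{proposition}

\begin{proof}
Let $x$ be fixed by $H$. Let $F$ be the map $g\mapsto gx$ near $e$, followed by a chart and a bounded linear functional. Regard elements of $\g$ as left-invariant vector fields, so that $lF=0$ for all $l\in L$. Put
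\[B(a,b)=a(bF)(e),\quad a,b\in E,\qquad c=zF(e).\]
The form $B$ is bounded, $B(a,l)=0$ for $l\in L$, and $B(a,b)-B(b,a)=c\,\omega(a,b)$.

If $c\neq0$, define $\Pi\in\LL(E)$ by $\omega(\Pi a,b)=B(a,b)/c$. Then $\Pi a$ is $\omega$-orthogonal to $L$, so $\Pi a\in L$. Also $\Pi l=l$ for $l\in L$. Thus $\Pi$ is a bounded projection onto $L$, a contradiction.

Hence $c=0$ for every functional, so the curve $t\mapsto\exp(tz)x$ has zero velocity at $t=0$. By equivariance its velocity vanishes for all $t$, and the curve is constant.
\end{proof}

\begin{example}
Let $V$ be a separable reflexive space which is not isomorphic to a Hilbert space, for instance $\ell^4$. By \cite{LT}, it has a closed subspace $W$ with no closed complement. Put
\[E=V\times V^*,\qquad\omega\big((v,\lambda),(v',\lambda')\big)=\lambda'(v)-\lambda(v'),\qquad L=W\times W^\perp.\]
By the Hahn--Banach theorem, $L$ is its own orthogonal. A bounded projection of $E$ onto $L$, restricted to $V$ and followed by the first component, would be a bounded projection of $V$ onto $W$. So Proposition \ref{prop:heis} applies. Together with Theorem \ref{thm:criterion}, this proves Theorem \ref{thm:main}.
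\end{example}

\subsection{Twisted sums}

The group $H$ above is not a stabilizer in any smooth action, so examples among orbits need a different source. Products of real sequences are taken coordinatewise. We write $\delta_i$ for the unit vectors, and $\one_n=\delta_1+\dots+\delta_n$. For $1<r<\infty$ and $u\in\ell^r$, let $\Omega_r(u)=u\log(|u|/\|u\|_r)$, with the value $0$ wherever $u$ vanishes. Put
\[Z_r=\{(y,u):u\in\ell^r,\ y-\Omega_r(u)\in\ell^r\},\qquad|(y,u)|=\|y-\Omega_r(u)\|_r+\|u\|_r.\]
Kalton and Peck \cite{KP} proved that $Z_r$ is a vector space, on which $|\cdot|$ is equivalent to a complete norm. The map $\pi(y,u)=u$ is a bounded surjection onto $\ell^r$, with kernel $\{(y,0)\}\cong\ell^r$. So $Z_r$ is separable and reflexive. Multiplication by a sequence of signs preserves $|\cdot|$. The following facts are of a kind familiar in this theory, and we include the proofs.

\begin{lemma}\label{lem:KP}
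\begin{enumerate}
\item[(1)] The formula $\beta((y,u),v)=(2yv,uv)$ defines a bounded bilinear map $Z_4\times\ell^4\to Z_2$. In particular, $((y,u),(y',u'))\mapsto yu'-y'u$ is a bounded bilinear map $Z_4\times Z_4\to\ell^2$.
\item[(2)] There is no bounded bilinear map $B:\ell^4\times\ell^4\to Z_2$ with $\pi B(u,v)=uv$.
\item[(3)] There is no bounded multilinear form $B$ on $Z_4\times(\ell^4)^3$ such that $B((y,0),u_1,u_2,u_3)$ is the sum of the sequence $yu_1u_2u_3$, for all $y,u_1,u_2,u_3\in\ell^4$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $(y,u)=(y-\Omega_4u,0)+(\Omega_4u,u)$. H\"older's inequality handles the first summand. For the second, assume by homogeneity that $\|u\|_4=\|v\|_4=1$. Then $\|uv\|_2\le1$, and
\[2\Omega_4(u)v-\Omega_2(uv)=uv\log\frac{|u|}{|v|}+uv\log\|uv\|_2.\]
Since $|st\log(s/t)|\le s^2+t^2$ for $s,t>0$, the right-hand side has $\ell^2$-norm at most $3$. The last assertion follows from $\beta((y,u),u')-\beta((y',u'),u)=(2(yu'-y'u),0)$.

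(2) Write $B(\delta_i,\delta_i)=(y^{(i)},\delta_i)$, and let $c_i$ be the $i$-th entry of $y^{(i)}$. As $\Omega_2(\delta_i)=0$, the sequence $c=(c_i)$ is bounded. For $\epsilon,\epsilon'\in\{\pm1\}^n$ and $\eta=\pm1$, multiply $B(\sum\epsilon_i\delta_i,\sum\epsilon'_i\delta_i)$ by the signs $(\epsilon_1\epsilon_1',\dots,\epsilon_n\epsilon_n',\eta,\eta,\dots)$. The average over all choices is $(c\one_n,\one_n)$, whose norm is therefore at most $C\sqrt n$. But $\Omega_2(\one_n)=-\frac12(\log n)\one_n$, so $|(c\one_n,\one_n)|\ge(\frac12\log n-\|c\|_\infty)\sqrt n$. This is a contradiction for large $n$.

(3) The numbers $c_i=B((0,\delta_i),\delta_i,\delta_i,\delta_i)$ are bounded. Let $\zeta=(\Omega_4\one_n,\one_n)$, so that $|\zeta|=n^{1/4}$. The average of $B(\epsilon\epsilon'\epsilon''\zeta,\epsilon\one_n,\epsilon'\one_n,\epsilon''\one_n)$ over three independent choices of signs is $\sum_{i\le n}(c_i-\frac14\log n)$. It must be $O(n)$, which is again a contradiction.
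\end{proof}

\subsection{Orbits versus leaves}

An \textbf{integral manifold} of a distribution is a $C^2$ map $i$, defined on a Banach manifold, whose differential at each point is injective with image equal to the distribution. The symplectic leaves of \cite{OR} are of this kind.

On $N=Z_2\times\ell^4$, consider the affine vector fields
\[Y_{\zeta,c}(a,v)=\big(2\beta(\zeta,v)+(c,0),\ u\big),\qquad\zeta=(y,u)\in Z_4,\ c\in\ell^2.\]
They satisfy $[Y_{\zeta,c},Y_{\zeta',c'}]=Y_{0,\,4(y'u-yu')}$. By Lemma \ref{lem:KP}(1), they form a two-step nilpotent Banach--Lie algebra $\g\cong Z_4\times\ell^2$. Their values at a point $(a,v)$ form the closed subspace $\{(a',u):\pi a'=2uv\}$. This is the kernel of the differential of
\[\Psi:N\to\ell^2,\qquad\Psi(a,v)=\pi a-v^2.\]

\begin{lemma}\label{lem:noleaf}
There is no $C^2$ map $i:S\to N$, defined on a manifold $S$, with the following properties: $d\Psi\circ di=0$, $i(s_0)=0$ for some $s_0$, and $di_{s_0}(\sigma u)=(0,u)$ for some bounded operator $\sigma:\ell^4\to T_{s_0}S$.
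\end{lemma}

\begin{proof}
Write $i=(i_1,i_2)$, in a chart around $s_0$. Near $s_0$ we have $\pi i_1=i_2^2$. Differentiating twice at $s_0$ gives $\pi D^2i_1(\sigma u,\sigma v)=2uv$, which contradicts Lemma \ref{lem:KP}(2).
\end{proof}

For an integral manifold of $\ker d\Psi$ through $0$, the operator $\sigma$ would exist by the closed graph theorem. So the Stefan--Sussmann theorem fails for the action algebroid $\g\ltimes N$, although its anchor has closed range at every point.

\begin{proof}[Proof of Theorem \ref{thm:leaves}]
Let $\mathrm{Aff}(N)=N^*\oplus\R$ be the space of continuous affine functions on $N$. Let $\kk=\g\ltimes\mathrm{Aff}(N)$, where $\mathrm{Aff}(N)$ is abelian and $[Y,f]=Y(f)$. The elements of $\g$ map $Z_2^*$ into $(\ell^4)^*\oplus\R$, map $(\ell^4)^*$ into $\R$, and annihilate $\R$. So $\kk$ is nilpotent. It is also separable and reflexive. Hence
\[\kk^*=\g^*\times N\times\R\]
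is a Banach Lie--Poisson space, with characteristic distribution $C_\nu=\{\nu\circ\ad_b:b\in\kk\}$.

The constant functions are central in $\kk$, so the $\R$-component of every vector in $C_\nu$ is zero. If $\nu=(\alpha,x,1)$, then $\nu$ restricts to $\mathrm{Aff}(N)$ as evaluation at $x$. The $N$-component of $\nu\circ\ad_{Y+f}$ is therefore $Y(x)\in\ker d\Psi_x$. Let $\mu=(0,0,1)$. Then $\mu\circ\ad_Y=(0,Y(0),0)$, so $C_\mu$ contains $(0,(0,u),0)$ for every $u\in\ell^4$.

Suppose that $i:S\to\kk^*$ is an integral manifold with $i(s_0)=\mu$. We may assume that $S$ is connected, so that the $\R$-component of $i$ equals $1$. Define $\sigma:\ell^4\to T_{s_0}S$ by $di_{s_0}(\sigma u)=(0,(0,u),0)$. It is bounded by the closed graph theorem. The $N$-component of $i$ now contradicts Lemma \ref{lem:noleaf}.
\end{proof}

\subsection{Extensions versus connections}

If $\Lambda$ is any bounded extension of $\rho$, then $\Gamma=\Lambda(g^{-1}dg)$ satisfies the condition on the torsion. This final subsection shows that the condition on the curvature cannot be omitted from Theorems \ref{thm:frob} and \ref{thm:criterion}.

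\begin{example}
Let $\mathcal Q$ be the Banach space of continuous polynomials of degree at most two on $\ell^4$. For $\zeta=(y,u)$ and $\zeta'=(y',u')$ in $Z_4$, define $\omega(\zeta,\zeta')\in\mathcal Q$ by
\[\omega(\zeta,\zeta')(v)=\sum_iv_i^2(y_iu_i'-y_i'u_i).\]
This is bounded by Lemma \ref{lem:KP}(1), and the cyclic sum of $\partial_u\omega(\zeta',\zeta'')$ vanishes. Hence
\[[(\zeta,f),(\zeta',f')]=\big(0,\ \partial_uf'-\partial_{u'}f+\omega(\zeta,\zeta')\big)\]
makes $\g=Z_4\times\mathcal Q$ a nilpotent Banach--Lie algebra. Let $G$ be $\g$ with the Baker--Campbell--Hausdorff product. The closed abelian subalgebra $\h=\{((y,0),f):f(0)=0\}$ is a Lie subgroup $H$. We have $X=\ell^4\times\R$, with $p(\zeta,f)=(u,f(0))$. The formula $\Lambda(\zeta,f)(u',t)=(0,-df_0(u'))$ is a bounded extension of $\rho$.

Nevertheless, $G/H$ is not a manifold. Otherwise, let $F$ be the $\R$-component of a first integral with differential $p$ at $e$. Regard elements of $\g$ as left-invariant vector fields, and put
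\[B(\zeta,\zeta_1,\zeta_2,\zeta_3)=\tfrac12(\zeta\zeta_1\zeta_2\zeta_3F)(e),\qquad\zeta,\zeta_j\in Z_4.\]
Let $l=(y,0)\in Z_4$. The elements $l$, $[l,\zeta_1]$ and $[[l,\zeta_1],\zeta_2]$ lie in $\h$, so they annihilate $F$. The element $[[[l,\zeta_1],\zeta_2],\zeta_3]$ is the constant polynomial $2\sum_i(yu_1u_2u_3)_i$. Commuting $l$ to the right, we see that $B$ vanishes when one of the $\zeta_j$ equals $l$, and that $B(l,\zeta_1,\zeta_2,\zeta_3)=\sum_i(yu_1u_2u_3)_i$. So $B$ descends to a bounded form on $Z_4\times(\ell^4)^3$, which contradicts Lemma \ref{lem:KP}(3).
\end{example}

\appendix
\section{Descent along weak submersions}\label{app}

This appendix contains the proof of Lemma \ref{lem:descent}. For linear quotient maps, part (2) is already used in \cite{GN}. We need the \textbf{Lyusternik--Graves theorem} \cite[Chapter 5]{DR}. It states that if $\Xi$ is a $C^1$ map between open subsets of Banach spaces and $d\Xi_{x_0}$ is onto, then there is a constant $C$ such that, for $x$ near $x_0$ and $y$ near $\Xi(x_0)$, there exists $\tilde x$ with
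\begin{equation}\label{eq:LG}
\Xi(\tilde x)=y,\qquad|\tilde x-x|\le C|y-\Xi(x)|.
\end{equation}
In particular, weak submersions are open. We begin with a linear statement.

\begin{lemma}\label{lem:family}
Let $S_x\in\LL(V,W)$ be a smooth family of operators, each bounded below, where $x$ ranges over an open subset of a Banach space $E$. Let $a(x)\in V$ be such that $b(x)=S_xa(x)$ is of class $C^k$. Then $a$ is of class $C^k$.
\end{lemma}

\begin{proof}
Near a given $x$ the operators are uniformly bounded below, and
\[S_{x+h}\big(a(x+h)-a(x)\big)=b(x+h)-b(x)-(S_{x+h}-S_x)a(x).\]
This proves the case $k=0$. If $k\ge1$, it gives $a(x+h)-a(x)=O(|h|)$, and hence
\[S_x\big(a(x+h)-a(x)\big)=db_x(h)-dS_x(h)a(x)+o(|h|).\]
The range of $S_x$ is closed, so it contains the values of the linear term. Thus $a$ is differentiable, with $S_x\circ da_x=db_x-dS_x(\cdot)a(x)$. By induction on $k$, the map $a$, and so the right-hand side, is $C^{k-1}$. Composition with $S_x$ is a smooth family of operators $\LL(E,V)\to\LL(E,W)$, each bounded below. Applying the induction hypothesis to this family shows that $da$ is $C^{k-1}$.
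\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:descent}]
(1) By the open mapping theorem, $A_x$ exists and is unique, and the operator $A\mapsto A\theta_x$ from $\LL(X,Y)$ to $\LL(E,Y)$ is bounded below. Now apply Lemma \ref{lem:family}.

(2) Since $\Xi$ is open, $f$ is continuous, so we may work in charts. Put $m=f\circ\Xi$. If $d\Xi_x(w)=0$, then \eqref{eq:LG} gives points $x+tw+O(t^2)$ in the fiber of $x$, whence $dm_x(w)=0$. By (1), $dm=A\,d\Xi$ with $A$ smooth. For $y$ near $\Xi(x)$, choose $\tilde x$ as in \eqref{eq:LG}. Then
\[f(y)-f(\Xi(x))=m(\tilde x)-m(x)=A_x\big(y-\Xi(x)\big)+O\big(|y-\Xi(x)|^2\big).\]
So $f$ is differentiable, and $df\circ\Xi=A$ is smooth. The same argument now applies to $df$, and inductively to all derivatives of $f$.

(3) Work in charts, and write $dm=A\,d\Xi$ by (1). Choose a ball around the given point on which $A$ and $D^2\Xi$ are bounded and \eqref{eq:LG} applies. Let $x,x'$ be points of this ball with $\Xi(x)=\Xi(x')$, at distance $d$. Along the segment joining them, the derivative of $\Xi$ has mean zero and varies by at most $Cd^2$. It is therefore bounded by $Cd^2$, and we obtain
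\begin{equation}\label{eq:quad}
|m(x)-m(x')|\le Cd^2.
\end{equation}
The value of $\Xi$ at the midpoint is also within $Cd^2$ of $\Xi(x)$. By \eqref{eq:LG}, the fiber of $x$ contains a point within $Cd^2$ of the midpoint. If $d$ is small, this point is within $\frac23d$ of both $x$ and $x'$.

Now let $x,x'$ lie in the same fiber and in a much smaller concentric ball $U$. Repeat the subdivision $n$ times. This gives a chain in the fiber from $x$ to $x'$, with $2^n$ steps of length at most $(\frac23)^nd$. All its points lie within $2d$ of $\{x,x'\}$, and hence in the original ball. By \eqref{eq:quad},
\[|m(x)-m(x')|\le C\,2^n\big(\tfrac49\big)^nd^2,\]
which tends to $0$. Thus $m=f\circ\Xi$ on $U$, and $f$ is smooth by (2).
\end{proof}

\begin{thebibliography}{99}

\bibitem{AN} J.~An, K.-H.~Neeb, An implicit function theorem for Banach spaces and some applications, \emph{Math.\ Z.} 262 (2009).

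\bibitem{BG} R.~G.~Bartle, L.~M.~Graves, Mappings between function spaces, \emph{Trans.\ Amer.\ Math.\ Soc.} 72 (1952).

\bibitem{BL} D.~Belti\c{t}\u{a}, G.~Larotonda, Unitary group orbits versus groupoid orbits of normal operators, \emph{J.\ Geom.\ Anal.} 33 (2023).

\bibitem{BR} D.~Belti\c{t}\u{a}, T.~S.~Ratiu, Symplectic leaves in real Banach Lie--Poisson spaces, \emph{Geom.\ Funct.\ Anal.} 15 (2005).

\bibitem{Bo} N.~Bourbaki, \emph{Groupes et alg\`ebres de Lie, Chapitres II et III}, Hermann, 1972.

\bibitem{CMS} A.~Cabrera, I.~M\u{a}rcu\c{t}, M.~A.~Salazar, On local integration of Lie brackets, \emph{J.\ Reine Angew.\ Math.} 760 (2020).

\bibitem{CF} M.~Crainic, R.~L.~Fernandes, Integrability of Lie brackets, \emph{Ann.\ of Math.} 157 (2003).

\bibitem{DR} A.~L.~Dontchev, R.~T.~Rockafellar, \emph{Implicit Functions and Solution Mappings}, second edition, Springer, 2014.

\bibitem{GN} H.~Gl\"ockner, K.-H.~Neeb, Banach--Lie quotients, enlargibility, and universal complexifications, \emph{J.\ Reine Angew.\ Math.} 560 (2003).

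\bibitem{KP} N.~J.~Kalton, N.~T.~Peck, Twisted sums of sequence spaces and the three space problem, \emph{Trans.\ Amer.\ Math.\ Soc.} 255 (1979).

\bibitem{LT} J.~Lindenstrauss, L.~Tzafriri, On the complemented subspaces problem, \emph{Israel J.\ Math.} 9 (1971).

\bibitem{Mo} P.~Molino, \emph{Riemannian Foliations}, Birkh\"auser, 1988.

\bibitem{Ne} K.-H.~Neeb, Towards a Lie theory of locally convex groups, \emph{Japan.\ J.\ Math.} 1 (2006).

\bibitem{No} K.~Nomizu, Invariant affine connections on homogeneous spaces, \emph{Amer.\ J.\ Math.} 76 (1954).

\bibitem{OR} A.~Odzijewicz, T.~S.~Ratiu, Banach Lie--Poisson spaces and reduction, \emph{Comm.\ Math.\ Phys.} 243 (2003).

\bibitem{Pe} F.~Pelletier, Integrability of weak distributions on Banach manifolds, \emph{Indag.\ Math.} 23 (2012).

\bibitem{Sh} A.~G.~Shaltut, Local integration of Banach-Lie algebroids, arXiv:2612.04748.

\end{thebibliography}

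\end{document}
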